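\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\title[Maxwell equations with H\"older parameters]{On global uniqueness for the time-harmonic Maxwell equations with H\"older continuous parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that electromagnetic boundary measurements at one frequency determine the permeability, the permittivity and the conductivity of a body, if these are H\"older continuous with any exponent greater than $1/2$. Their boundary values are not assumed to be known, and the boundary is only required to have measure zero. We also show that $1/2$ is the threshold exponent for unique continuation for the isotropic Maxwell equations.
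\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a body occupying a bounded non-empty open set $\Omega\subset\R^3$, with magnetic permeability $\mu$, electric permittivity $\varepsilon$ and conductivity $\sigma$. These are bounded real functions, and the first two have a positive lower bound. Fix a frequency $\omega>0$ and put $\gamma=\varepsilon+i\sigma/\omega$. The electric and magnetic fields then obey
\begin{equation}\label{eq:maxwell}
\nabla\times H+i\omega\gamma E=0,\qquad \nabla\times E-i\omega\mu H=0.
\end{equation}
If $E$ and $\nabla\times E$ are in $L^2(\Omega;\C^3)$, the tangential trace of $E$ is the distribution
\[
\Phi\in C_0^\infty(\R^3;\C^3)\longmapsto\int_\Omega(\nabla\times E)\cdot\Phi-E\cdot(\nabla\times\Phi)\dd x .
\]
On a Lipschitz boundary with outer normal $\nu$ this is $\nu\times E$. The \emph{Cauchy data set} $C(\mu,\varepsilon,\sigma;\omega)$ is formed by the pairs of tangential traces of the solutions $(E,H)\in L^2(\Omega;\C^6)$ of \eqref{eq:maxwell}. The inverse boundary value problem (IBVP) asks whether this set determines $\mu$, $\varepsilon$ and $\sigma$.

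Caro and Zhou \cite{CZ} proved that it does if $\partial\Omega$ is Lipschitz and the parameters are in $C^1(\overline\Omega)$ and known to first order on $\partial\Omega$. Pichler \cite{Pi} extended this to Lipschitz parameters with known boundary values. We know of no result for rougher parameters. Our main theorem needs only a little more than half a derivative. We write $f\in C^s(\overline\Omega)$ if $|f(x)-f(y)|\le C|x-y|^s$ for all $x,y\in\overline\Omega$.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^3$ be a bounded non-empty open set whose boundary has Lebesgue measure zero. Let $\omega>0$ and $1/2<s\le1$. For $j\in\{1,2\}$, let $\mu_j,\varepsilon_j,\sigma_j\in C^s(\overline\Omega)$ be real, with $\mu_j,\varepsilon_j>0$ in $\overline\Omega$. Then
\[
C(\mu_1,\varepsilon_1,\sigma_1;\omega)=C(\mu_2,\varepsilon_2,\sigma_2;\omega)\quad\Longrightarrow\quad\mu_1=\mu_2,\ \ \varepsilon_1=\varepsilon_2,\ \ \sigma_1=\sigma_2 .
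\]
\end{theorem}

No frequency is excluded. Our second result explains the exponent.

\begin{theorem}\label{th:ucp}
Let $\omega>0$.
\begin{itemize}
\item[(a)] Let $s>1/2$, let $\Omega$ be connected and let $\mu,\varepsilon,\sigma\in C^s(\overline\Omega)$ be as in Theorem \ref{th:main}. A solution of \eqref{eq:maxwell} in $\Omega$ that vanishes in a non-empty open set vanishes identically.
\item[(b)] Let $0<s<1/2$. There are a ball $\Omega$, positive functions $\mu\in C^\infty(\overline\Omega)$ and $\varepsilon,\sigma\in C^s(\overline\Omega)$, and a non-trivial continuous solution of \eqref{eq:maxwell} in $\Omega$ that vanishes in a non-empty open set.
\end{itemize}
\end{theorem}

Part (b) implies that the estimate on which our proof rests, Proposition \ref{prop:carleman}, has no analogue for $s<1/2$. It is not a counterexample to uniqueness in the IBVP. That question remains open for $0<s\le1/2$ and for bounded measurable parameters.

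The IBVP goes back to Somersalo, Isaacson and Cheney \cite{SIC}. Colton and P\"aiv\"arinta \cite{CP} treated the scattering problem with constant permeability. Global uniqueness for $C^3$ parameters is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}, and Ola and Somersalo \cite{OS} found the reduction to a matrix Schr\"odinger equation on which \cite{CZ} and \cite{Pi} are built. Boundary determination at low regularity was studied by Caro, Lai, Lin and Zhou \cite{CLLZ}. For anisotropic media, unique continuation holds in the Lipschitz class \cite{NW} and can fail below it \cite{De}.

The model for all this work is the conductivity problem of Calder\'on, solved for smooth conductivities by Sylvester and Uhlmann \cite{SU} with complex geometrical optics (CGO) solutions. In dimension three, uniqueness was then obtained in $C^1$ \cite{HT}, in the Lipschitz class \cite{CR} and in $W^{1,3}\cap L^\infty$ \cite{Ha}. Very recently Liu \cite{Li} reached $C^s$ for $s>0.8146\ldots$. Chen, Jiang, Liu and Tao \cite{CJLT} reached $W^{1,2}\cap L^\infty$ and $C^s$ for $s>\sqrt3-1$, and they announce $s>11/16$. For bounded measurable conductivities there is a counterexample \cite{O1}. Thus the H\"older range in Theorem \ref{th:main} is wider than the one known for the scalar problem.

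We do not use CGO solutions. We construct a kernel $K(x,y)$, defined for $x\ne y$, that solves the equations of one medium in $x$ and those of the other in $y$. Its flux through small spheres transforms solutions for one medium into solutions for the other. Such a mixed Green kernel and its flux are the basis of the recent preprint \cite{O2} on the smooth anisotropic Calder\'on problem, which is the closest earlier work in method. Our construction of $K$ and our estimates for it are different, and they use no derivatives of the parameters.

There are three steps. First we prove a Carleman estimate for the weight $e^{\rho\cdot x}$ with a constant of size $\exp(C|\rho|^{2-2s})$. For this we convexify the weight, as in \cite{CR}, and smooth the parameters at the scale $1/|\rho|$. Smoothing at a scale tied to the large parameter appears in \cite{PPU}, and Liu \cite{Li} uses it to prove unique continuation for the conductivity equation in $C^{1/2}$. Second, since the constant is subexponential for $s>1/2$, we can define $K$ by a telescoping series in $\rho$. This only gives $|K|\le\exp(C|x-y|^{-\kappa})$. Third, we observe that $K$, suitably normalized, almost solves the ultrahyperbolic equation $(\Delta_x-\Delta_y)K=0$. We deduce that its leading singularity is that of the Green kernel of empty space, and this identifies the parameters.

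Section \ref{sec:aux} reduces \eqref{eq:maxwell} to a second order equation, and Section \ref{sec:carleman} contains the Carleman estimate. The kernel is constructed in Section \ref{sec:kernel} and estimated in Section \ref{sec:diagonal}. Theorems \ref{th:main} and \ref{th:ucp} are proved in Sections \ref{sec:uniqueness} and \ref{sec:ucp}. An appendix collects some analytic tools.

\section{An auxiliary second order equation}\label{sec:aux}

Except in Section \ref{sub:example}, we fix $1/2<s<1$; this is no loss of generality. The dot product is bilinear, $\|\cdot\|$ is the $L^2$ norm, $[\,\cdot\,]_s$ is the H\"older seminorm, and $B_r=\{|x|<r\}$. We write $\jb{\xi}_t=(t^2+|\xi|^2)^{1/2}$ and $D=-i\nabla$.

A \emph{medium} is a pair $(\gamma,\mu)$ of bounded complex functions on $\R^3$ with $[\gamma]_s+[\mu]_s<\infty$ whose real parts have a positive lower bound. For $U=(E,H)$ we set
\[
\M U=(\nabla\times H+i\omega\gamma E,\ \nabla\times E-i\omega\mu H),\qquad AU=(\gamma^{1/2}E,\ \mu^{1/2}H),
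\]
using principal branches. The operator $\M$ equals its formal transpose. The substitution
\begin{equation}\label{eq:symmetry}
(E,H,\gamma,\mu)\mapsto(H,-E,\mu,\gamma)
\end{equation}
interchanges the two components of $\M U$, up to sign.

Fix an even function $0\le\phi\in C_0^\infty(B_1)$ with integral one. For $\tau\ge1$ let $\phi_\tau=\tau^3\phi(\tau\,\cdot)$, and denote the mollification $\phi_\tau*f$ by $f_\tau$. If $f$ depends on $\tau$, we write $f=\Oo(\tau^{-r})$ when $\|f\|_\infty+\tau^{-s}[f]_s\lesssim\tau^{-r}$. This norm is submultiplicative. We call $R$ a \emph{remainder} if $R=\Oo(\tau^{-s})$ and
\begin{equation}\label{eq:remainder}
R=R'+\nabla\cdot Y,\qquad\|R'\|_\infty\lesssim\tau^{-2s},\qquad\|Y\|_\infty\lesssim\tau^{-1-s}.
\end{equation}
Condition \eqref{eq:remainder} says that the low frequencies of $R$ are smaller than $R$ itself. It will be needed in Section \ref{sec:diagonal}.

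Anything that is $\Oo(\tau^{-2s})$ is a remainder. If $g$ is bounded and $[g]_s<\infty$, then $g-g_\tau$ and $\tau^{-|\alpha|}\partial^\alpha g_\tau$, for $|\alpha|\ge1$, are $\Oo(\tau^{-s})$. Hence $\tau^{-2}\partial_i\partial_jg_\tau$ is a remainder. So is $g-g_\tau$, because $\int y\phi\dd y=0$ gives
\[
g-g_\tau=\nabla\cdot Y,\qquad Y(x)=\frac1\tau\int_0^1\!\!\int y\,\phi(y)\big(g(x-ty/\tau)-g(x)\big)\dd y\dd t .
\]
By the power series, $e^{\pm(g-g_\tau)}-1$ are remainders too.

\begin{proposition}\label{prop:second}
Given a medium, there are matrix functions $R_\alpha$ and $Q_\alpha$, depending on $\tau\ge1$, such that the entries of $R_\alpha$ are remainders, $\|Q_\alpha\|_\infty\lesssim1$, and
\begin{equation}\label{eq:second}
\Delta(AU)=\tau^2\sum_{|\alpha|\le2}(\tau^{-1}\partial)^\alpha\big(R_\alpha AU+Q_\alpha\M U\big)
\end{equation}
in every open set where $U$ and $\M U$ are locally square integrable.
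\end{proposition}

\begin{proof}
By \eqref{eq:symmetry} it suffices to treat $V=\gamma^{1/2}E$. Write $\M U=(F^1,F^2)$, $g=\frac12\log\gamma$, $a=e^{g_\tau}$ and $b=\nabla g_\tau$. Since $aE-V=(e^{g_\tau-g}-1)V$, we may consider $\Delta(aE)$ in place of $\Delta V$. The identity $\Delta=\nabla\nabla\cdot-\nabla\times\nabla\times$ and the product rules give
\begin{equation}\label{eq:identity}
\begin{split}
\Delta(aE)={}&(\nabla\cdot b+b\cdot b-2\nabla b)\,aE\\
&+(\nabla-b)\big(a^{-1}\nabla\cdot(a^2E)\big)-(\nabla+b)\times(a\nabla\times E),
\end{split}
\end{equation}
where $\nabla b$ is the Hessian of $g_\tau$. The first term has the required form, because $\tau^{-2}\nabla b$ is a remainder, $\tau^{-1}b=\Oo(\tau^{-s})$ and $aE=(1+\Oo(\tau^{-s}))V$.

For the second term, write $a^2E=\gamma E+arV$ with the remainder $r=2\sinh(g_\tau-g)$. As $i\omega\nabla\cdot(\gamma E)=\nabla\cdot F^1$, we have $a^{-1}\nabla\cdot(a^2E)=(\nabla+b)\cdot f$ with $f=rV+(i\omega a)^{-1}F^1$. Moreover,
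\[
(\partial_i-b_i)(\partial_j+b_j)f_j=\partial_i\partial_jf_j+\partial_i(b_jf_j)-\partial_j(b_if_j)+(\partial_jb_i-b_ib_j)f_j .
\]
In the normalization of \eqref{eq:second}, the resulting coefficients of $V$ are $r$ and terms $\Oo(\tau^{-2s})$, and those of $F^1$ are bounded.

In the third term we substitute $\nabla\times E=i\omega\mu H+F^2$ and
\[
\nabla\times(a\mu H)=\nabla\times\big(a(\mu-\mu_\tau)H\big)+\nabla(a\mu_\tau)\times H+a\mu_\tau(F^1-i\omega\gamma E).
\]
All the resulting coefficients of $AU$ are $\Oo(\tau^{-1-s})$, hence remainders, and those of $\M U$ are bounded.
\end{proof}

\section{A Carleman estimate}\label{sec:carleman}

Fix a medium and a ball $B$ centred at the origin. Let $\D$ be the space of $U\in L^2(\R^3;\C^6)$ supported in $\overline B$ with $\M U\in L^2(\R^3;\C^6)$. It does not depend on the medium. By dilation and mollification, $C_0^\infty(B;\C^6)$ is dense in $\D$ for the graph norm. Put $\beta=2-2s\in(0,1)$.

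\begin{proposition}\label{prop:carleman}
There is a constant $C$ such that, for all $\rho\in\R^3$ and $U\in\D$,
\begin{equation}\label{eq:carleman}
\|e^{\rho\cdot x}U\|\le Ce^{C|\rho|^\beta}\|e^{\rho\cdot x}\M U\| .
\end{equation}
\end{proposition}

\begin{proof}
Since $B$ is bounded, it suffices to consider large $\tau=|\rho|$. Let
\[
\varphi=\rho\cdot x+M|x|^2/2,\qquad M=C_0\tau^\beta,\qquad\Delta_\varphi=e^\varphi\Delta e^{-\varphi}.
\]
We take $\tau$ large in terms of $C_0$, so that $M\le\tau$ and $\tau/2\le|\nabla\varphi|\le2\tau$ in $2B$. The implicit constants below do not depend on $C_0$. By \eqref{eq:commutator}, $M^{1/2}\|\jb{D}_\tau v\|\le\|\Delta_\varphi v\|$ for $v\in C_0^\infty(2B)$. Lemma \ref{lem:shift}(b) turns this into
\[
M^{1/2}\|\jb{D}_\tau^{-1}v\|\le4\|\jb{D}_\tau^{-2}\Delta_\varphi v\|
\]
for $v\in L^2$ supported in $\overline B$. We also have
\[
\jb{D}_\tau^2v=-\Delta_\varphi v-2\nabla\cdot(v\nabla\varphi)+(\tau^2+|\nabla\varphi|^2+\Delta\varphi)v .
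\]
Hence, by Lemma \ref{lem:shift}(a),
\[
\|v\|\lesssim\|\jb{D}_\tau^{-2}\Delta_\varphi v\|+\tau\|\jb{D}_\tau^{-1}v\|\lesssim\tau M^{-1/2}\|\jb{D}_\tau^{-2}\Delta_\varphi v\| .
\]
Take $v=e^\varphi AU$, use \eqref{eq:second}, and move $e^\varphi$ inside the derivatives. This gives
\[
\|v\|\lesssim\tau M^{-1/2}\big(\tau^{-s}\|v\|+\|e^\varphi\M U\|\big)=C_0^{-1/2}\big(\|v\|+\tau^s\|e^\varphi\M U\|\big).
\]
For large $C_0$ the first term is absorbed. Finally $|\varphi-\rho\cdot x|\lesssim M$ in $B$.
\end{proof}

Let $\Nn=\{U\in L^2(B;\C^6):\M U=0\text{ in }B\}$. By Lemma \ref{lem:interior} its elements are locally $C^s$. The following consequences of \eqref{eq:carleman} are obtained by classical duality arguments; compare \cite{Ho,Ma}.

\begin{proposition}\label{prop:solve}
\begin{itemize}
\item[(a)] For every $\rho\in\R^3$ there is a linear operator $S_\rho$ on $L^2(B;\C^6)$ with $\M S_\rho F=F$ in $B$ and $\|e^{\rho\cdot x}S_\rho F\|\le Ce^{C|\rho|^\beta}\|e^{\rho\cdot x}F\|$.
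\item[(b)] There is a bounded operator $G$ on $L^2(B;\C^6)$ with $\M GF=F$ in $B$ for all $F$, and $G\M\Phi=\Phi$ for $\Phi\in\D$.
\item[(c)] For every $x_0\in B$ we have $\{U(x_0):U\in\Nn\}=\C^6$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:carleman}, $\M$ is injective on $\D$ and $\M\D$ is closed in $L^2(B;\C^6)$.

(a) By \eqref{eq:carleman} for $-\rho$, the functional $\M\Phi\mapsto\int F\cdot\Phi$ on $\M\D$ is bounded by $Ce^{C|\rho|^\beta}\|e^{\rho\cdot x}F\|\,\|e^{-\rho\cdot x}\M\Phi\|$. Extend it by zero on the orthogonal complement of $\M\D$ for this weighted norm, and let $S_\rho F$ be the function that represents it.

(b) Put $G=\M^{-1}$ on $\M\D$, and $G=S_0$ on the orthogonal complement.

(c) Let $b\Subset b'\subset B$ be balls centred at $x_0$ and let $U$ be a solution in $b'$. We claim that $U$ is a limit in $L^2(b)$ of elements of $\Nn$. Suppose that $F\in L^2$ is supported in $\overline b$ and annihilates $\Nn$. As $\Nn$ is the annihilator of the closed space $\M\D$, we have $F=\M\Phi$ with $\Phi\in\D$. Letting $\rho\to\infty$ along each ray in \eqref{eq:carleman}, we find $\supp\Phi\subset\overline b$. Hence $\int F\cdot U=0$, and the claim follows. By Lemma \ref{lem:interior}, $U(x_0)$ belongs to the subspace in (c).

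It remains to find local solutions with value near a given $p\in\C^6$. Choose an affine $U^0$ with $U^0(x_0)=p$ and $(\M U^0)(x_0)=0$. Then $|\M U^0|\lesssim|x-x_0|^s$. If $b_r$ is the ball of radius $r$ about $x_0$, the field $U_r=U^0-G(\mathbf 1_{b_r}\M U^0)$ is a solution in $b_r$, and $\|U_r-p\|_{L^2(b_r)}\lesssim r^{3/2+s}$. So $U_r(x_0+r\,\cdot)\to p$ in $L^2(B_1)$ as $r\to0$. By Lemma \ref{lem:interior} these functions are bounded in $C^s(B_{1/2})$, and therefore $U_r(x_0)\to p$.
\end{proof}

\section{An integral formula}\label{sec:kernel}

We now assume the hypotheses of Theorem \ref{th:main}, including the equality of the Cauchy data sets. After a dilation, which changes $\omega$, we may suppose that $\overline\Omega\subset B_1$. We take $B=B_6$. Extend $(\gamma_j,\mu_j)$ to a medium, by extending and truncating the real and imaginary parts. An index $j$ on $\M$, $A$, $\Nn$ or $G$ refers to the $j$-th medium.

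Let $U\in L^2(\Omega;\C^6)$ solve $\M_1U=0$ in $\Omega$. There is a solution $U'$ of $\M_2U'=0$ in $\Omega$ with the same tangential traces. By the definition of the traces, the extension $Z$ of $U'-U$ by zero satisfies
\begin{equation}\label{eq:Z}
Z\in\D,\qquad\M_2Z=\mathbf 1_\Omega(\M_1-\M_2)U .
\end{equation}
Note that $\M_1-\M_2$ is multiplication by a bounded matrix.

\subsection{The parameters on the boundary}
We use solutions with a pole of high order outside $\overline\Omega$, in the spirit of Alessandrini \cite{Al}.

\begin{lemma}\label{lem:boundary}
We have $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$ on the boundary of $\R^3\setminus\overline\Omega$.
\end{lemma}

\begin{proof}
Suppose that $U_j=(E_j,H_j)$ and $\M_jU_j$ are square integrable near $\overline\Omega$, and that $\M_jU_j=0$ in $\Omega$. Take $U=U_1$ in \eqref{eq:Z}. Then $\int\M_2Z\cdot U_2=\int Z\cdot\M_2U_2=0$, that is,
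\begin{equation}\label{eq:alessandrini}
\int_\Omega(\gamma_1-\gamma_2)E_1\cdot E_2-(\mu_1-\mu_2)H_1\cdot H_2\dd x=0 .
\end{equation}

Let $x_0$ be a point of the boundary in question and let $0<\delta<1$. Choose $y\notin\overline\Omega$ and $x_1\in\Omega$ within $\delta$ of $x_0$. Write $x_1-y=re$ with $r>0$ and $|e|=1$, and let $e'\perp e$ be a unit vector. For a positive integer $N$, the function
\[
u(x)=\big((e+ie')\cdot(x-y)\big)^N|x-y|^{-2N-1}
\]
is harmonic for $x\neq y$ and homogeneous of degree $-N-1$ in $x-y$. Therefore
\[
\nabla\times\big((x-y)\times\nabla u\big)=N\nabla u .
\]
We have $|\nabla u|\lesssim N|x-y|^{-N-2}$ everywhere, while $|\nabla u|\ge|u|/|x-y|\ge c(2r)^{-N}$ in a fixed neighbourhood of $x_1$. Let $\Theta=\|\nabla u\|_{L^2(\Omega)}$. It follows that, as $N\to\infty$, the part of $\Omega$ where $|x-y|>3r$ contributes $o(\Theta^2)$ to $\Theta^2$. In the remaining part, $|x-x_0|\le7\delta$.

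Put $u_1=u$, $u_2=\overline u$ and
\[
U_j^0=\big(\nabla u_j,\ -i\omega\gamma_j(x_0)N^{-1}(x-y)\times\nabla u_j\big),\qquad U_j=U_j^0-G_j(\mathbf 1_\Omega\M_jU^0_j).
\]
The first component of $\M_jU_j^0$ is $i\omega(\gamma_j-\gamma_j(x_0))\nabla u_j$, and the second is $O(|\nabla u|/N)$. So $\|U_j-(\nabla u_j,0)\|_{L^2(\Omega)}\le(C\delta^s+o(1))\Theta$, with $C$ independent of $\delta$. Divide \eqref{eq:alessandrini} by $\Theta^2$ and let $N\to\infty$. We get $|\gamma_1(x_0)-\gamma_2(x_0)|\lesssim\delta^s$, and $\delta$ is arbitrary. The permeabilities are treated by \eqref{eq:symmetry}.
\end{proof}

By the lemma, the extensions by zero of $\gamma_2-\gamma_1$ and $\mu_2-\mu_1$ from $\overline\Omega$ are in $C^s(\R^3)$. So we can choose the two media again, in such a way that they coincide outside $\overline\Omega$ and equal $(1,1)$ outside $B_1$. We keep this choice until the end of Section \ref{sec:uniqueness}.

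Since $\partial\Omega$ has measure zero, $\M_1-\M_2$ now vanishes almost everywhere outside $\Omega$. For $U\in\Nn_1$ put $WU=U+Z$, with $Z$ as in \eqref{eq:Z}. Then $\M_2WU=0$. By \eqref{eq:carleman}, $Z$ is unique and $\|Z\|\lesssim\|U\|$. We thus have a bounded linear map
\[
W:\Nn_1\to\Nn_2,\qquad WU=U\ \text{ in }B\setminus\overline\Omega .
\]

\subsection{The construction of $K$}
Let $\M_0$ be the operator of the medium $(1,1)$. Since $\M_0^2=\nabla\times\nabla\times-\,\omega^2$ on each of the two fields, $\M_0$ has the two-sided fundamental solution
\[
G_0(z)=\M_0\big(I+\omega^{-2}\nabla\nabla\cdot\big)\frac{e^{i\omega|z|}}{4\pi|z|}.
\]
The third derivatives cancel because $\nabla\times\nabla=0$. Hence $|\partial^\alpha G_0(z)|\lesssim|z|^{-3-|\alpha|}$ for $0<|z|\le1$. For a smooth function $\eta$, the commutator
\[
[\M,\eta](E,H)=(\nabla\eta\times H,\nabla\eta\times E)
\]
does not depend on the medium.

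\begin{proposition}\label{prop:kernel}
There is a continuous $6\times6$ matrix function $K(x,y)$, defined for $x\ne y$ in $B$, with the following properties.
\begin{itemize}
\item[(a)] Its columns solve $\M_2V=0$ in $x$, and its rows solve $\M_1V=0$ in $y$.
\item[(b)] For $0<r\le1$, the $C^s$ norm of $K$ on $\{|x|,|y|\le11/2,\ |x-y|\ge r\}$ is at most $\exp(Cr^{-\kappa})$, where $\kappa=\beta/(1-\beta)$.
\item[(c)] $K(x,y)-G_0(x-y)$ extends smoothly to $(B\setminus\overline{B_1})^2$.
\item[(d)] If $U\in\Nn_1$, $y\in B$, and $\eta\in C_0^\infty(B)$ equals $1$ near $y$, then
\begin{equation}\label{eq:formula}
U(y)^t=-\int(WU)(x)^t\,[\M,\eta]K(x,y)\dd x .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $S_\rho$ be the operators of Proposition \ref{prop:solve} for the first medium. Define bounded operators on $L^2(B;\C^6)$ by
\[
K_\rho F=S_\rho F+W(G_1F-S_\rho F).
\]
Then $K_\rho F=G_1F$ outside $\overline\Omega$, whatever $\rho$ is. Also $\M_2K_\rho F=F+(\M_2-\M_1)S_\rho F$, so
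\begin{equation}\label{eq:defect}
\|e^{\rho\cdot x}\M_2K_\rho F\|\le Ce^{C|\rho|^\beta}\|e^{\rho\cdot x}F\| .
\end{equation}
The difference $(K_\rho-K_{\rho'})F$ is supported in $\overline\Omega$, so it belongs to $\D$. By \eqref{eq:carleman} and \eqref{eq:defect},
\begin{equation}\label{eq:step}
\|e^{\rho\cdot x}(K_\rho-K_{\rho'})F\|\le Ce^{C|\rho|^\beta}\|e^{\rho\cdot x}F\|\qquad\text{if }|\rho-\rho'|\le1 .
\end{equation}

Let $b,b'\subset B$ be balls at distance $r>0$ from each other, and set
\[
\lambda(\rho)=\inf\{\rho\cdot(x-y):x\in b',\ y\in b\}.
\]
This function is concave and positively homogeneous, and $\lambda(e)=r$ for some unit vector $e$. By \eqref{eq:step}, the norm of $K_\rho-K_{\rho'}$ from $L^2(b)$ to $L^2(b')$ is at most $C\exp(C|\rho|^\beta-\lambda(\rho))$. Since $\beta<1$, the limit
\[
T=\lim_{n\to\infty}K_{ne}:L^2(b)\to L^2(b')
\]
exists in norm for every unit vector $e$ with $\lambda(e)>0$. It does not depend on $e$. Indeed, if $e'$ is another such vector, the segment from $ne$ to $ne'$ is covered in $2n$ steps of length at most one, and on it $|\rho|\le n$ and $\lambda(\rho)\ge n\min(\lambda(e),\lambda(e'))$. It follows that the operators $T$ are compatible with shrinking the balls. Moreover,
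\begin{equation}\label{eq:Tnorm}
\|T\|\le\|K_0\|+C\sum_{n\ge0}e^{Cn^\beta-rn}\le\exp(C'r^{-\kappa}).
\end{equation}

By \eqref{eq:defect}, $\M_2TF=0$ in $b'$. Next let $F=\M_1\Phi$ with $\Phi\in C_0^\infty(b)$. Then $G_1F=\Phi$, so $K_\rho F$ itself belongs to $\D$. Now \eqref{eq:carleman} and \eqref{eq:defect} show that $T\M_1\Phi=0$.

By Lemma \ref{lem:interior}, $F\mapsto TF(x)$ is bounded for each $x\in b'$. So $TF(x)=\int K(x,y)F(y)\dd y$, where $x\mapsto K(x,\cdot)$ is locally $C^s$ with values in $L^2(b)$. The rows of $K(x,\cdot)$ solve $\M_1V=0$, because $T\M_1\Phi=0$. Applying Lemma \ref{lem:interior} to these rows and to their differences, we see that $K$ is locally $C^s$ in both variables. If both balls have radius $r\le1$, the $C^s$ norm of $K$ on the product of the concentric balls of radius $r/2$ is at most $Cr^{-3-s}\|T\|$. These local kernels fit together, and \eqref{eq:Tnorm} gives (b). Letting $F$ tend to a point mass gives the statement about the columns in (a).

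For $x\notin\overline\Omega$ and $y\ne x$, the function $K$ is the Schwartz kernel of $G_1$. In $(B\setminus\overline{B_1})^2$, the difference of that Schwartz kernel and $G_0(x-y)$ is annihilated by $\M_0$ in each variable, by Proposition \ref{prop:solve}(b). So it is annihilated by $\Delta_x+\Delta_y+2\omega^2$, and (c) follows.

To prove (d), assume first that $\eta=1$ near $\overline\Omega$ as well. For $F$ supported close to $y$,
\[
0=\int U\cdot\M_1(\eta G_1F)\dd x=\int U\cdot F\dd x+\int U\cdot[\M,\eta]G_1F\dd x .
\]
On $\supp\nabla\eta$ we have $U=WU$, and $G_1F$ is given by the kernel $K$. This yields \eqref{eq:formula}. The right-hand side of \eqref{eq:formula} does not depend on $\eta$: for two choices $\eta$ and $\eta'$, the integrals differ by $\int(WU)^t\M_2\big((\eta-\eta')K(\cdot,y)\big)\dd x=0$.
\end{proof}

\section{The kernel near the diagonal}\label{sec:diagonal}

In this section we use (a), (b) and (c) of Proposition \ref{prop:kernel} to find the leading singularity of $K$. For $|X|\le5$ and $0<|z|\le1$, set
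\[
u(X,z)=A_2(x)K(x,y)A_1(y),\qquad x=X+z/2,\quad y=X-z/2 .
\]

\begin{theorem}\label{th:diagonal}
As $j\to\infty$,
\[
\int_{2^{-j}\le|z|\le2^{1-j}}\int_{B_3}|u(X,z)-G_0(z)|\dd X\dd z\longrightarrow0 .
\]
\end{theorem}

\subsection{The rescaled equations}
For an integer $j\ge1$ we write
\[
d=2^{-j},\qquad u_j(X,z)=d^3u(X,dz),\qquad g_j(z)=d^3G_0(dz).
\]
For $0<|z|\le1/d$, the bounds for $G_0$ and Proposition \ref{prop:kernel}(c) give
\begin{equation}\label{eq:outside}
\begin{gathered}
|\partial^\alpha g_j(z)|\lesssim|z|^{-3-|\alpha|},\\
|u_j-g_j|+|\nabla(u_j-g_j)|\lesssim d^3\quad\text{if }2\le|X|\le5 .
\end{gathered}
\end{equation}

Let $m\ge1$ be a parameter and put $\tau=m/d$. In the new variables $x=X+dz/2$ and $y=X-dz/2$, so
\[
\fd:=\tau^{-1}(\nabla_x,\nabla_y)=\Big(\frac{\nabla_X}{2\tau}+\frac{\nabla_z}m,\ \frac{\nabla_X}{2\tau}-\frac{\nabla_z}m\Big).
\]
We shall use the operators
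\[
P=d(\Delta_x-\Delta_y)=2\nabla_X\cdot\nabla_z,\qquad J=1-\tfrac12\,\fd\cdot\fd=1-\frac{\Delta_X}{4\tau^2}-\frac{\Delta_z}{m^2}.
\]
Proposition \ref{prop:second}, applied to the columns and to the rows, gives
\begin{equation}\label{eq:system}
Pu_j=m\tau\sum_{|\alpha|\le2}\fd^\alpha(\mathbf R_\alpha u_j),\qquad(J-1)u_j=\sum_{|\alpha|\le2}\fd^\alpha(\mathbf R'_\alpha u_j).
\end{equation}
Here $\mathbf R_\alpha$ and $\mathbf R_\alpha'$ act linearly on the entries of $u_j$, and their coefficients are sums of remainders evaluated at $x$ or at $y$. For fixed $z$, these coefficients are remainders as functions of $X$, uniformly in $z$.

We measure half a derivative in $X$ and none in $z$. With $\Lambda=\jb{D_X}_m$, let
\[
\|v\|_{m,S}=\|\Lambda^{1/2}v\|_{L^2(\R^3\times S)},\qquad\|v\|_m=\|v\|_{m,\R^3}.
\]
Then $\|v\|_{1,S}\le\|v\|_{m,S}\le m^{1/2}\|v\|_{1,S}$. By interpolation between $L^2$ and $H^1$,
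\begin{equation}\label{eq:lipschitz}
\|fv\|_{m,S}\lesssim\sup_{\R^3\times S}\big(|f|+m^{-1}|\nabla_Xf|\big)\,\|v\|_{m,S}.
\end{equation}
By Lemma \ref{lem:multiplier}, each coefficient $\mathbf R$ in \eqref{eq:system} satisfies
\begin{equation}\label{eq:R}
\|\mathbf Rv\|_{m,S}+m^{1/2}\tau\|\Lambda^{-1/2}\mathbf Rv\|_{L^2(\R^3\times S)}\lesssim\tau^{1/2-s}\|v\|_{m,S}.
\end{equation}

Fix $\chi_0\in C_0^\infty(B_4)$ equal to $1$ in $B_3$, and $\chi_1\in C_0^\infty((1/2,4))$ equal to $1$ in $[3/4,3]$. Let $\chi(X,z)=\chi_0(X)\chi_1(|z|)$. Given a smooth real function $\psi$ on $\R^3\times(\R^3\setminus\{0\})$ and $j\ge2$, put
\begin{equation}\label{eq:v}
v=\chi e^{m\psi}u_j,\qquad\E=\sum_{1\le|\alpha|\le2}\|(\partial^\alpha\chi)e^{m\psi}u_j\|_m .
\end{equation}
Both $\|v\|_m$ and $\E$ are finite, since compactly supported $C^s$ functions are in $H^{1/2}$.

\begin{lemma}\label{lem:local}
Let $P_{m\psi}=e^{m\psi}Pe^{-m\psi}$. Uniformly in $j\ge2$ and $m\ge1$,
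\begin{equation}\label{eq:localP}
\|\Lambda^{-1/2}J^{-1}P_{m\psi}v\|\lesssim m^{1/2}\big(\tau^{1/2-s}\|v\|_m+\E\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:localJ}
Jv=\sum_{|\alpha|\le1}\fd^\alpha(c_\alpha v+f_\alpha)+\sum_{|\alpha|\le2}\fd^\alpha f'_\alpha,
\end{equation}
where the $c_\alpha$ stay in a bounded subset of $C_0^\infty(\R^6)$, $\|f_\alpha\|_m\lesssim\E$, and $\|f_\alpha'\|_m\lesssim\tau^{1/2-s}(\|v\|_m+\E)$.
\end{lemma}

\begin{proof}
Let $q=\chi e^{m\psi}$. We move $q$ inside the derivatives in \eqref{eq:system} by the formula
\begin{equation}\label{eq:leibniz}
q\,\fd^\alpha f=\sum_{\alpha'\le\alpha}(-1)^{|\alpha'|}\binom\alpha{\alpha'}\fd^{\alpha-\alpha'}\big((\fd^{\alpha'}q)f\big).
\end{equation}
The vector fields $m\fd$ have bounded constant coefficients. So, for $|\alpha'|\le2$, we have $(\fd^{\alpha'}q)u_j=cv+f$, with $c$ in a bounded subset of $C_0^\infty$ and $\|f\|_m\lesssim\E$. Now \eqref{eq:localJ} follows from \eqref{eq:system}, \eqref{eq:R} and
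\[
Jv=v+q(J-1)u_j-\fd\cdot\big((\fd q)u_j\big)+\tfrac12(\fd\cdot\fd q)u_j .
\]

Next, $P_{m\psi}v=qPu_j+e^{m\psi}[P,\chi]u_j$. The symbols of $J^{-1}\fd^\alpha$ are bounded for $|\alpha|\le2$. By \eqref{eq:R}, the first term therefore contributes at most $Cm^{1/2}\tau^{1/2-s}(\|v\|_m+\E)$ to \eqref{eq:localP}. Since
\[
[P,\chi]u_j=2\nabla_X\cdot(u_j\nabla_z\chi)+2\nabla_z\cdot(u_j\nabla_X\chi)-(P\chi)u_j,
\]
the second term is a sum of expressions $\partial_Xf$, $\partial_zf$ and $mf$ with $\|f\|_m\lesssim\E$. The symbols of $J^{-1}\partial_X$, $J^{-1}\partial_z$ and $mJ^{-1}$ are bounded by that of $\Lambda$. So this term contributes at most $C\E$.
\end{proof}

\subsection{A doubling estimate}
Let $\Sigma=\{1\le|z|\le2\}$ and
\[
n_j=\|\chi_0u_j\|_{1,\Sigma},\qquad N_j=1+\max_{1\le i\le j}n_i .
\]
A change of variables gives
\begin{equation}\label{eq:scaling}
\|\chi_0u_j\|_{1,2^l\Sigma}=2^{-3l/2}n_{j-l}\qquad(l<j).
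\end{equation}
So far we only know, from Proposition \ref{prop:kernel}(b), that $\log N_j\lesssim2^{\kappa j}$. We improve this by a Carleman estimate for $P$. The point is that the weight may be as flat as we like on the outer shells.

\begin{lemma}\label{lem:doubling}
There is a constant $C$ such that $N_{j+1}\le CN_j$ for all $j$.
\end{lemma}

\begin{proof}
Fix $0<\theta<2^{-\kappa}/6$. Choose a smooth function $h$ on $(0,\infty)$ with
\[
h'>0,\qquad h(3/4)=-1,\qquad h(1)=0,\qquad h(4)=\theta,
\]
and regard it as a radial function of $z$. Let $\psi=h+\delta|X|^2/2$, with $\delta>0$ small, and let $O=B_5\times\{1/4<|z|<5\}$. We require that $\delta|X|^2/2\le\theta$ in $B_5$.

We claim that, for small $\delta$ and large $m$,
\begin{equation}\label{eq:carlemanP}
m^{1/2}\|\jb{D}_mf\|\lesssim\|P_{m\psi}f\|,\qquad f\in C_0^\infty(O),
\end{equation}
where $D$ acts in all six variables. Since $P\psi=0$, inequality \eqref{eq:commutator} reads
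\begin{align*}
\tfrac14\|P_{m\psi}f\|^2\ge{}&m^2\|\nabla h\cdot\nabla_Xf+\delta X\cdot\nabla_zf\|^2\\
&+m\int\delta|\nabla_zf|^2+\nabla^2h(\nabla_Xf,\nabla_X\overline f)\\
&+m^3\int\big(\delta|\nabla h|^2+\delta^2\nabla^2h(X,X)\big)|f|^2 .
\end{align*}
In the directions orthogonal to $z$, the Hessian $\nabla^2h$ equals $h'/|z|>0$. Hence $\nabla^2h\ge cI-C\nabla h\otimes\nabla h$ in $O$, with $c,C>0$ depending only on $h$. Also
\[
|\nabla h\cdot\nabla_Xf|^2\le2|\nabla h\cdot\nabla_Xf+\delta X\cdot\nabla_zf|^2+50\delta^2|\nabla_zf|^2 .
\]
The terms containing $\delta^2$ are absorbed when $\delta$ is small. The remaining negative term is absorbed by the first line when $m$ is large. This proves \eqref{eq:carlemanP}, and we now fix $\delta$.

Let $v$ and $\E$ be as in \eqref{eq:v}. Apply Lemma \ref{lem:shift}(b) to \eqref{eq:carlemanP}, with $t=m$ and the multiplier $\Lambda^{-1/2}J^{-1}$. Together with \eqref{eq:localP}, this gives
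\[
\|J^{-1}v\|_m\lesssim\tau^{1/2-s}\|v\|_m+\E .
\]
On the other hand, \eqref{eq:localJ} and Lemma \ref{lem:shift}(a) give
\[
\|v\|_m\lesssim\|J^{-1/2}v\|_m+\tau^{1/2-s}\|v\|_m+\E .
\]
We have $\|J^{-1/2}v\|_m^2\le\|v\|_m\|J^{-1}v\|_m$, $\tau\ge m$ and $s>1/2$. Hence $\|v\|_m\lesssim\E$ for large $m$, uniformly in $j\ge2$.

Since $\psi\ge0$ for $z\in\Sigma$, \eqref{eq:lipschitz} gives $n_j\lesssim\|v\|_m$. The terms of $\E$ in which $\chi_0$ is differentiated are $O(m^{1/2}e^{2\theta m})$, by \eqref{eq:outside}. In the other terms, either $1/2\le|z|\le3/4$ and $\psi\le\theta-1$, or $3\le|z|\le4$ and $\psi\le2\theta$. We estimate them by \eqref{eq:lipschitz}, after cutting off $e^{m\psi}$ outside $B_5$, and by \eqref{eq:scaling}. The result is
\[
n_j\lesssim m^{1/2}\big(e^{(\theta-1)m}n_{j+1}+e^{2\theta m}(n_{j-1}+1)\big).
\]
So there is $m_0\ge2$ such that
\[
N_j\le e^{-m/2}N_{j+1}+e^{3\theta m}N_{j-1}\qquad\text{for all }j\ge2,\ m\ge m_0 .
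\]

Let $\ell_j=\log(N_j/N_{j-1})\ge0$ and choose $m=m_0+2\ell_{j+1}$. The first term on the right is then at most $N_j/2$, and we obtain $\ell_j\le C+6\theta\ell_{j+1}$. Iterating $l$ times,
\[
\ell_j\le\frac C{1-6\theta}+(6\theta)^l\ell_{j+l}.
\]
The last term tends to zero as $l\to\infty$, because $\ell_{j+l}\lesssim2^{\kappa(j+l)}$ and $6\theta2^\kappa<1$.
\end{proof}

\subsection{The leading singularity}
After a Fourier transform in $X$, the operator $P$ is a directional derivative in $z$. We integrate it from the outer shells inwards. Let $w_j=\chi_0(u_j-g_j)$.

\begin{lemma}\label{lem:small}
We have $\|w_j\|_{1,\Sigma}=o(N_j)$ as $j\to\infty$.
\end{lemma}

\begin{proof}
In this proof $m=1$, $\tau=1/d$ and $\psi=0$. By \eqref{eq:outside}, \eqref{eq:scaling} and Lemma \ref{lem:doubling},
\begin{equation}\label{eq:shells}
\|\chi_0u_j\|_{1,2^l\Sigma}+\|w_j\|_{1,2^l\Sigma}\lesssim2^{-3l/2}N_j\qquad(-1\le l<j).
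\end{equation}
Fix $0<\delta<1/8$ and a power of two $L\ge2$, and let $j$ be so large that $4Ld\le1$. Constants depend on $\delta$ and $L$ only where this is indicated. Let $\Pi$ be convolution with $\phi_{\tau/\delta}(X)\phi_{1/\delta}(z)$.

The symbol of $1-\Pi$ is bounded by a constant times that of $\min(1,\delta J^{1/2})$. In \eqref{eq:v} we have $\|v\|_1+\E\lesssim N_j$, so \eqref{eq:localJ} gives $\|v-\Pi v\|_1\lesssim(\delta+d^{s-1/2})N_j$. The functions $\chi g_j$ are bounded in $C_0^\infty$. Therefore
\begin{equation}\label{eq:high}
\|w_j-\Pi w_j\|_{1,\Sigma}\lesssim(\delta+d^{s-1/2})N_j .
\end{equation}

Since $g_j$ does not depend on $X$,
\[
Pw_j=\chi_0Pu_j+2\nabla\chi_0\cdot\nabla_z(u_j-g_j).
\]
The second term is $O(d^3)$. By \eqref{eq:system} and \eqref{eq:leibniz}, the first is a sum of terms $\tau\fd^\alpha(\mathbf Rf)$ with $\|f\|_{1,\{1/2\le|z|\le4L\}}\le C_LN_j$. The operators $\Pi\fd^\alpha$ are convolutions with kernels supported in $|z|\le\delta$, of $L^1$ norm at most $C_\delta$. So \eqref{eq:R} gives
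\begin{equation}\label{eq:Pw}
\|\Lambda^{-1/2}P\Pi w_j\|_{L^2(\R^3\times\{1\le|z|\le2L\})}\le C_{\delta,L}\,d^{s-1/2}N_j .
\end{equation}

Let $e$ be a unit vector. If $z\in\Sigma$ and $\pm z\cdot e\ge0$, the segment from $z$ to $z\pm Le$ stays in $\{1\le|z|\le2L\}$ and ends in $L\Sigma$. Hence every smooth function $f$ of $z$ satisfies
\[
\|f\|_{L^2(\Sigma)}\le2\|f\|_{L^2(L\Sigma)}+2L\|e\cdot\nabla f\|_{L^2(1\le|z|\le2L)} .
\]
Let $f(k,z)$ be the Fourier transform of $\Pi w_j$ in $X$, so that $2ik\cdot\nabla_zf$ is the transform of $P\Pi w_j$. For $|k|\ge\delta$ we apply the last inequality with $e=k/|k|$, multiply by $\jb{k}_1^{1/2}$, and take the $L^2$ norm in $k$. For $|k|<\delta$ we use $|f(k,z)|\lesssim\|\Pi w_j(\cdot,z)\|$, which holds because $\Pi w_j$ is supported in $|X|\le5$. By \eqref{eq:shells} and \eqref{eq:Pw},
\[
\|\Pi w_j\|_{1,\Sigma}\le C(L^{-3/2}+\delta^{3/2})N_j+C_{\delta,L}\,d^{s-1/2}N_j .
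\]
With \eqref{eq:high}, this shows that $\limsup_j\|w_j\|_{1,\Sigma}/N_j\lesssim L^{-3/2}+\delta$. Now let $L\to\infty$ and $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:diagonal}]
By \eqref{eq:outside} and Lemma \ref{lem:small}, $n_j\le C+N_j/2$ for all $j$. Taking the maximum over the indices up to $j$, we see that $N_j$ is bounded. Hence $\|w_j\|_{1,\Sigma}\to0$. The integral in the theorem equals $\int_\Sigma\int_{B_3}|w_j|\dd X\dd z$, so it tends to zero.
\end{proof}

\section{Proof of uniqueness}\label{sec:uniqueness}

We now insert Theorem \ref{th:diagonal} in the integral formula \eqref{eq:formula}.

\begin{lemma}\label{lem:gauge}
For every $U\in\Nn_1$ we have $A_1U=A_2WU$ in $B_2$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:kernel} and Theorem \ref{th:diagonal} also apply when both media are $(\gamma_2,\mu_2)$ and $W$ is the identity. Let $K'$ be the kernel obtained in that case, and put
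\[
V(x,y)=K(x,y)A_1(y)-K'(x,y)A_2(y).
\]
Both kernels are compared with the same $G_0$ in Theorem \ref{th:diagonal}. So, with $d=2^{-j}$,
\begin{equation}\label{eq:Vsmall}
\int_{B_2}\int_{d\le|x-y|\le2d}|V(x,y)|\dd x\dd y\longrightarrow0 .
\end{equation}
Fix $\eta_0\in C_0^\infty(B_2)$ equal to $1$ in $B_1$. For $y\in B_2$, let $\eta(x)=\eta_0((x-y)/d)$. Formula \eqref{eq:formula}, used for $K$ and for $K'$, gives
\begin{equation}\label{eq:difference}
(A_1U-A_2WU)(y)^t=-\int(WU)^t\,[\M,\eta]V(\cdot,y)\dd x .
\end{equation}

We have to compensate for $|\nabla\eta|\sim1/d$. Write $WU=(E,H)$, and let $(E',H')$ be a column of $V(\cdot,y)$. It solves the equations of the second medium for $x\ne y$. The corresponding entry of the integral in \eqref{eq:difference} is
\[
\int E\cdot(\nabla\eta\times H')+H\cdot(\nabla\eta\times E')\dd x .
\]
The fields $E$ and $\nabla\times E$ are continuous. By the Poincar\'e homotopy formula, $E=\nabla p+E^\sharp$, where
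\[
p(y+z)=\int_0^1E(y+tz)\cdot z\dd t,\qquad E^\sharp(y+z)=\int_0^1t\,(\nabla\times E)(y+tz)\times z\dd t .
\]
Both are $O(d)$ on $\supp\eta$, uniformly in $y$. Integrating by parts and using $\nabla\times H'=-i\omega\gamma_2E'$, we find
\[
\int E\cdot(\nabla\eta\times H')\dd x=\int E^\sharp\cdot(\nabla\eta\times H')-i\omega\gamma_2\,p\,\nabla\eta\cdot E'\dd x .
\]
The other term is handled in the same way. Thus
\[
|(A_1U-A_2WU)(y)|\lesssim\int_{d\le|x-y|\le2d}|V(x,y)|\dd x,
\]
and the lemma follows from \eqref{eq:Vsmall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $a=\gamma_1^{1/2}/\gamma_2^{1/2}$ and $b=\mu_1^{1/2}/\mu_2^{1/2}$. By Lemma \ref{lem:gauge}, for every $(E,H)\in\Nn_1$ the pair $(aE,bH)$ solves the equations of the second medium in $B_2$. Hence
\[
\nabla\times(aE)-a\nabla\times E=cH,\qquad c=i\omega(\mu_2b-\mu_1a),
\]
and both curls are continuous. We use a commutator identity of the type found in \cite{CET}:
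\begin{multline*}
\big((\nabla\times(aE))_\tau-a(\nabla\times E)_\tau-\nabla a_\tau\times E\big)(x)\\
=\int\nabla\phi_\tau(x-y)\times\big(a(y)-a(x)\big)\big(E(y)-E(x)\big)\dd y .
\end{multline*}
The right-hand side is $O(\tau^{1-2s})$. So $\nabla a_\tau\times E\to cH$ locally uniformly in $B_2$ as $\tau\to\infty$.

Let $x_0\in B_2$. By Proposition \ref{prop:solve}(c), there are two elements of $\Nn_1$ whose electric fields are linearly independent at $x_0$ and whose magnetic fields vanish there. It follows that $\nabla a_\tau$ converges uniformly near $x_0$, and that the limit vanishes at $x_0$. Thus $a$ is continuously differentiable in $B_2$ and $\nabla a=0$. Since $a=1$ outside $B_1$, we conclude that $\gamma_1=\gamma_2$. By \eqref{eq:symmetry}, the same argument gives $\mu_1=\mu_2$.
\end{proof}

\section{The threshold for unique continuation}\label{sec:ucp}

\subsection{Proof of Theorem \ref{th:ucp}(a)}
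Let $\Phi$ be an orientation preserving conformal map, with $(\Phi')^t\Phi'=\ell^2I$ and $\ell>0$. Pulling back $E$ and $H$ as $1$-forms takes solutions for $(\gamma,\mu)$ to solutions for $(\ell\,\gamma\circ\Phi,\ \ell\,\mu\circ\Phi)$.

Suppose that a solution $U$ vanishes in an open set but not identically. Then there is a closed ball in $\Omega$ that meets $\supp U$ at exactly one point, and this point lies on its boundary. Apply the inversion in this ball, composed with a reflection, and move the point to the origin. We get a solution $U$ near $0$ and a unit vector $e$ such that $0\in\supp U$ and $e\cdot x<0$ on $\supp U\setminus\{0\}$. Extend the parameters from a neighbourhood of $0$ to a medium, and let $\eta$ be a cut-off with small support that equals $1$ near $0$. Then $\M(\eta U)$ is supported in $\{e\cdot x\le-\delta\}$ for some $\delta>0$. Apply \eqref{eq:carleman} to $\eta U$ with $\rho=\tau e$, and let $\tau\to\infty$. This gives $U=0$ near $0$, a contradiction. \qed

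\medskip
This argument only needs \eqref{eq:carleman} with a constant $e^{o(|\rho|)}$. By the example that follows, even that weaker estimate fails for some $C^s$ medium when $s<1/2$.

\subsection{Proof of Theorem \ref{th:ucp}(b)}\label{sub:example}
Let $0<s<1/2$. We first work with a scalar equation in the plane, with coordinates $(x,t)$. As in the examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, the solution is passed from one decaying mode to the next across a sequence of strips. As in Meshkov's example \cite{Me}, we use a complex coefficient.

Let $c_0=1/(1+i)$ and $\lambda(\xi)=(\xi^2-\omega^2/c_0)^{1/2}=|\xi|+O(1/|\xi|)$. For $n\ge n_0$, with $n_0$ large, put
\[
k_n=n^{1/s},\qquad h_n=n/k_n,\qquad t_n=-8\sum_{l\ge n}h_l .
\]
The series converges because $s<1/2$. The functions
\[
e_n=a_n\exp\big(i(-1)^nk_nx-\lambda(k_n)t\big)
\]
solve $c_0\Delta e_n+\omega^2e_n=0$. Since $(k_{n+1}-k_n)h_n$ is bounded, we can choose the constants $a_n>0$ successively so that
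\begin{equation}\label{eq:ratio}
C^{-1}\le|e_{n+1}/e_n|\le1/2\qquad\text{for }t_n\le t\le t_{n+1}.
\end{equation}
Then $|e_{n+1}(\cdot,t_{n+1})|\le e^{-7n}|e_n(\cdot,t_n)|$. In the first half of the strip $t_n\le t\le t_{n+1}$ we shall pass from $e_n$ to $e_n+e_{n+1}$, and in the second half from $e_n+e_{n+1}$ to $e_{n+1}$.

\emph{Step 1: one transition.} Each transition goes from $v+\alpha_-v^*$ to $v+\alpha_+v^*$, where $\{v,v^*\}=\{e_n,e_{n+1}\}$ and $\{\alpha_-,\alpha_+\}=\{0,1\}$. Write $h=h_n$. After a translation in $t$ and a division by a constant, the half strip is $|t|\le2h$ and
\[
v=e^{i\xi_0x-\lambda_0t},\qquad v^*=a\,e^{i\xi_1x-\lambda_1t},\qquad|a|\sim1,\quad\xi_0\xi_1<0 .
\]
Here, for all $l\ge0$, we write $\xi_l=\xi_0+l(\xi_1-\xi_0)$ and $\lambda_l=\lambda(\xi_l)$. Let $f(t)=f_0(t/h)$, where $f_0\in C_0^\infty((-1,1))$ is fixed, non-negative and not zero. For a number $\epsilon\in\C$ to be chosen, consider
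\[
c=c_0\big(1+\epsilon f(t)e^{i(\xi_1-\xi_0)x}\big),\qquad u=\sum_{l\ge0}u_l(t)e^{i\xi_lx},\qquad u_0=e^{-\lambda_0t}.
\]
The equation $\nabla\cdot(c\nabla u)+\omega^2u=0$ becomes the triangular system
\[
\lambda_l^2u_l-u_l''=\epsilon\big((fu_{l-1}')'-\xi_l\xi_{l-1}fu_{l-1}\big),\qquad l\ge1 .
\]
We solve it by convolution with $e^{-\lambda_l|t|}/(2\lambda_l)$, adding $\alpha_-ae^{-\lambda_1t}$ when $l=1$. For $l=1$ and $t\ge h$ the convolution equals
\[
\epsilon\,e^{-\lambda_1t}\,\frac{\lambda_0\lambda_1-\xi_0\xi_1}{2\lambda_1}\int f(r)e^{(\lambda_1-\lambda_0)r}\dd r .
\]
The number $(\lambda_1-\lambda_0)h$ is bounded, and its imaginary part tends to zero. As $\xi_0\xi_1<0$, the factor that follows $\epsilon e^{-\lambda_1t}$ has modulus comparable to $k_nh=n$. So there is $\epsilon=O(1/n)$ for which $u_1=\alpha_+ae^{-\lambda_1t}$ when $t\ge h$.

Let $b_l=\sup_{|t|\le2h}|e^{\lambda_0t}|(|u_l|+|u_l'|/|\xi_l|)$. To estimate $b_l$, move the outer derivative in $(fu'_{l-1})'$ onto the convolution kernel. For $l=1$ this gives $b_1\lesssim1+|\epsilon|k_nh\lesssim1$. For $l\ge2$ we have $\operatorname{Re}(\lambda_l-\lambda_0)\ge|\xi_l|/2\ge3k_n/2$, and it gives $b_l\lesssim|\epsilon|b_{l-1}$. Thus the series converges in $C^1$ to a solution, which is smooth by ellipticity, and $|u|+|\nabla u|/k_n\lesssim|v|$.

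On each side of $[-h,h]$, every convolution is a multiple of $e^{-\lambda_l|t|}$. Therefore
\[
u=v+\alpha_\pm v^*+r,\qquad|\partial^\alpha r|\le C_\alpha e^{-n/2}|v|\qquad\text{for }3h/2\le\pm t\le2h .
\]

\emph{Step 2: removing the tails.} Multiply $r$ by a fixed smooth function of $t/h$ that equals $1$ near $|t|=3h/2$ and $0$ near $|t|=2h$. Call the modified function $u^\flat$, and set
\[
F=c\nabla u^\flat,\qquad\tilde u=-\omega^{-2}\nabla\cdot F .
\]
Then $\tilde u=u^\flat$ except where the cut-off varies. There, both $\nabla\tilde u$ and $F/c_0$ differ from $p=\nabla(v+\alpha_\pm v^*)$ by $O(e^{-n/3}|v|)$, and the same holds for each derivative.

We have $\nabla e_n=k_ne_n\big(((-1)^ni,-1)+o(1)\big)$. By \eqref{eq:ratio}, the vector $q=p/(k_nv)$ therefore stays in a compact subset of $\C^2$ that contains no complex multiple of a real vector. Its derivatives grow at most polynomially in $n$. Consider the map $(\tilde c,S)\mapsto\tilde cSq$, where $\tilde c\in\C$ and $S$ is a real symmetric matrix with determinant one. Its differential at $(c_0,I)$ is injective, because $q$ is not an eigenvector of any non-zero real symmetric matrix with trace zero. Both spaces have real dimension four. So the inverse function theorem gives smooth functions $\tilde c$ and $S$ with
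\[
F=\tilde c\,S\nabla\tilde u,
\]
such that $\tilde c-c_0$, $S-I$ and each of their derivatives are $O(e^{-n/4})$. They equal $c_0$ and $I$ where the cut-off is locally constant. In the rest of the half strip we put $\tilde c=c$ and $S=I$.

\emph{Step 3: conclusion.} Put the half strips together, and set $\tilde u=0$, $\tilde c=c_0$, $S=I$ for $t\ge0$. Then $S$ is smooth, $\tilde u$ is $C^1$, and
\[
\nabla\cdot(\tilde c\,S\nabla\tilde u)+\omega^2\tilde u=0\qquad\text{for }t>t_{n_0}.
\]
In the $n$-th strip, $|\tilde c-c_0|\lesssim1/n=k_n^{-s}$ and $|\nabla\tilde c|\lesssim k_n^{1-s}$, and $\tilde c=c_0$ on the edges. Hence $\tilde c\in C^s$. Also $\tilde u=e_n\ne0$ on the line $t=t_n$, so the origin belongs to $\supp\tilde u$.

Near the origin take smooth isothermal coordinates $\Phi$, so that $\Phi'S(\Phi')^t=(\det\Phi')I$ and $\det\Phi'>0$. In these coordinates the equation is
\[
\nabla\cdot(\tilde c\,\nabla\tilde u)+\omega^2\mu\tilde u=0,\qquad\mu=1/\det\Phi' .
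\]
Add a third variable, on which nothing depends, and define
\[
\gamma=1/\tilde c,\qquad H=(0,0,\tilde u),\qquad E=i\omega^{-1}\tilde c\,\nabla\times H .
\]
These fields solve \eqref{eq:maxwell} in a small ball about $(\Phi(0),0)$. They vanish in an open subset of it, but not identically. Since $\gamma$ is close to $1+i$, both $\varepsilon=\operatorname{Re}\gamma$ and $\sigma=\omega\operatorname{Im}\gamma$ are positive. \qed

\appendix
\section{Analytic tools}

\subsection{Local regularity}
The next estimate is known; see \cite{Alb} for more general results.

\begin{lemma}\label{lem:interior}
Fix a medium. Let $b$ be a ball of radius $r\le1$, and let $b/2$ be the concentric ball of half the radius. If $U\in L^2(b;\C^6)$ and $\M U=0$, then
\[
\|U\|_{L^\infty(b/2)}+r^s[U]_{s,b/2}\le Cr^{-3/2}\|U\|_{L^2(b)} .
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:maxwell} together with $\nabla\cdot(\gamma E)=\nabla\cdot(\mu H)=0$. Dilating to $r=1$ only decreases $\omega$ and the H\"older seminorms. For a cut-off $\eta$, write $\eta E=\nabla p+E'$ with $E'=\nabla\times(-\Delta)^{-1}\nabla\times(\eta E)$. If $U\in L^q_{\rm loc}$ with $2\le q<\infty$, then $E'\in W^{1,q}_{\rm loc}$. Where $\eta=1$ we have $\nabla\cdot(\gamma\nabla p)=-\nabla\cdot(\gamma E')$, which is a strongly elliptic system for $\operatorname{Re}p$ and $\operatorname{Im}p$. By the interior $L^q$ and Schauder estimates \cite[Chapters 5 and 7]{GM}, $\nabla p$ is locally in $L^6$, or in $C^{s'}$ with $0<s'\le s$, whenever $E'$ is. The same holds for $H$. Taking in turn $q=2$, $q=6$ and $q$ large, we find that $U$ is locally in $L^6$, in $C^{1/2}$ and in $C^s$, with the corresponding bounds.
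\end{proof}

\subsection{Multiplication by a remainder}

\begin{lemma}\label{lem:multiplier}
Let $R$ be a remainder, let $1\le m\le\tau$, and let $\Lambda=\jb{D}_m$ on $\R^3$. Then
\[
\|\Lambda^{1/2}(Rv)\|\lesssim\tau^{1/2-s}\|\Lambda^{1/2}v\|,\qquad\|\Lambda^{-1/2}(Rv)\|\lesssim m^{-1/2}\tau^{-1/2-s}\|\Lambda^{1/2}v\| .
\]
\end{lemma}

\begin{proof}
We have $\|\Lambda^{1/2}v\|^2\sim m\|v\|^2+\int\|v(\cdot+y)-v\|^2|y|^{-4}\dd y$. The first estimate follows, because $\|R\|_\infty\lesssim\tau^{-s}$ and, for $s>1/2$,
\[
\int\|R(\cdot+y)-R\|_\infty^2\,|y|^{-4}\dd y\lesssim\int\min(|y|,\tau^{-1})^{2s}|y|^{-4}\dd y\lesssim\tau^{1-2s}.
\]

For the second, we bound $\int Rvw$ when $\|\Lambda^{1/2}v\|=\|\Lambda^{1/2}w\|=1$, using \eqref{eq:remainder}. The term $R'$ contributes at most $C\tau^{-2s}/m$, which is small enough. For $\lambda\in\{m,2m,4m,\dots\}$, let $v^\lambda$ be the part of $v$ with frequencies $\lambda\le\jb{\xi}_m<2\lambda$. Then $\|v^\lambda\|\le\lambda^{-1/2}$, and similarly for $w$. Using either $\|\nabla\cdot Y\|_\infty\lesssim\tau^{-s}$ or an integration by parts,
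\[
\Big|\int(\nabla\cdot Y)\,v^\lambda w^\nu\dd x\Big|\lesssim\tau^{-s}\min\Big(1,\frac{\max(\lambda,\nu)}\tau\Big)(\lambda\nu)^{-1/2}.
\]
Summing first over the smaller frequency, we get at most
\[
C\tau^{-s}m^{-1/2}\sum_\lambda\min(1,\lambda/\tau)\lambda^{-1/2}\lesssim m^{-1/2}\tau^{-1/2-s}.\qedhere
\]
\end{proof}

\subsection{Conjugated operators}
Let $P=\nabla\cdot g\nabla$ on $\R^n$, where $g$ is a constant real symmetric matrix. Let $\varphi$ be smooth and real, and put $Y=g\nabla\varphi$. The operator $e^\varphi Pe^{-\varphi}$ has symmetric part $P+Y\cdot\nabla\varphi$ and antisymmetric part $-2Y\cdot\nabla-P\varphi$. Computing their commutator gives the classical inequality (compare \cite[Chapter VIII]{Ho})
\begin{equation}\label{eq:commutator}
\begin{split}
\|e^\varphi P(e^{-\varphi}v)\|^2\ge{}&\|2Y\cdot\nabla v+(P\varphi)v\|^2+4\int\nabla^2\varphi(g\nabla v,g\nabla\overline v)\\
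&+\int\big(4\nabla^2\varphi(Y,Y)-P^2\varphi\big)|v|^2,\qquad v\in C_0^\infty .
\end{split}
\end{equation}

We finally need to shift such estimates to other norms, as is done in \cite{ST}. For $t\ge1$, call a positive function $\varpi$ on $\R^n$ a \emph{$t$-weight} if
\[
\varpi(\xi)\le(1+|\xi-\xi'|/t)^N\varpi(\xi')\qquad\text{for all }\xi,\xi',
\]
with a fixed exponent $N\ge1$. Products and real powers of $t$-weights are $t$-weights, with another exponent. The function $\jb{\xi}_t$ is a $t$-weight, and the symbols of $\Lambda$ and $J$ in Section \ref{sec:diagonal} are $m$-weights.

\begin{lemma}\label{lem:shift}
Let $\mathcal B$ be a bounded subset of $C_0^\infty(\R^n)$ and let $\varpi$ be a $t$-weight.
\begin{itemize}
\item[(a)] For $c\in\mathcal B$ we have $\|[\varpi(D),c]v\|\le Ct^{-1}\|\varpi(D)v\|$, with $C$ depending only on $\mathcal B$ and $N$. In particular $\|\varpi(D)(cv)\|\lesssim\|\varpi(D)v\|$.
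\item[(b)] Let $L=P+t\sum_ia_i\partial_i+t^2a_0$ in an open set $O$, with all $a_i\in\mathcal B$, and let $Q\subset O$ be compact. Suppose that $\Gamma\|\jb{D}_tv\|\le\|Lv\|$ for $v\in C_0^\infty(O)$, and that $|\xi|^2\varpi(\xi)$ is bounded. If $t$ and $\Gamma$ exceed a constant depending only on $P$, $\mathcal B$, $N$, $O$ and $Q$, then
\[
\Gamma\|\jb{D}_t\varpi(D)v\|\le4\|\varpi(D)Lv\|
\]
for all $v\in L^2$ supported in $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\varpi(\xi)-\varpi(\xi')|\lesssim t^{-1}(1+|\xi-\xi'|)^N\varpi(\xi')$. Part (a) follows from Young's inequality and the decay of $\widehat c$.

Both sides of the inequality in (b) are continuous on $L^2$. After enlarging $Q$ slightly, we may therefore assume that $v$ is smooth. Take $\eta\in C_0^\infty(O)$ with $0\le\eta\le1$ and $\eta=1$ near $Q$. Let $f=\varpi(D)v$. Then $(1-\eta)f=[\varpi(D),\eta]v$. Part (a), applied to $\jb{\xi}_t\varpi$ and to $\jb{\xi}_t$, gives
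\[
\|\jb{D}_t(1-\eta)f\|\le Ct^{-1}\|\jb{D}_tf\| .
\]
Next,
\[
L(\eta f)=\eta\,\varpi(D)Lv+\eta\,[L,\varpi(D)]v+[L,\eta]f .
\]
Since $P$ commutes with $\varpi(D)$, part (a) bounds the norm of the second term by $C\|\jb{D}_tf\|$. The third term obeys the same bound. For large $t$, the hypothesis applied to $\eta f$ now gives
\[
\tfrac12\Gamma\|\jb{D}_tf\|\le\|\varpi(D)Lv\|+C\|\jb{D}_tf\| .
\]
The last term is absorbed when $\Gamma\ge4C$.
\end{proof}

\end{document}
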